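\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\nb}{\nabla}
\newcommand{\tnb}{\widetilde\nabla}
\newcommand{\pr}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\cd}{cd}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\title{On the sharp thresholds for conservation of the Hamiltonian in SQG and its generalizations}
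\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Isett and Ma proved that weak solutions of the mSQG equations with $0\le\de\le 1/2$ conserve the Hamiltonian under conjecturally optimal assumptions. We extend their theorem to $0\le\de<1$, weaken its hypotheses, and show that throughout this range none of its three exponents can be lowered. For SQG on the torus, the class $L^r_tL^p_x$ forces conservation exactly when $\min(r,p)\ge3$. For any $p<3$, any two smooth states can be joined by an SQG solution in $C_tL^p_x$, so solutions in Resnick's class $L_t^\infty L^2_x$ are not unique. We also obtain Onsager's conjecture for $1/2<\de<1$, and the sharp time integrability in Onsager's theorem for 2D Euler.
\end{abstract}

\tableofcontents

\section{Introduction}

The 2D Euler and surface quasi-geostrophic (SQG) equations are the cases $\de=0$ and $\de=1/2$ of the mSQG family of active scalar equations
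\[
\pr_t\theta+u\cdot\nb\theta=0,\qquad u=u[\theta]=\nb^\perp\La^{-2+2\de}\theta,\qquad \La=\sqrt{-\Delta}.
\]
We consider $0\le\de<1$; at $\de=1$ the nonlinearity vanishes. Smooth solutions conserve the Hamiltonian
\[
H(t)=\int|\La^{-1+\de}\theta(t,x)|^2\,dx .
\]
The nonlinearity extends continuously to $\dot H^{-1+\de}$, and a \emph{weak solution} is a distributional solution of class $L^2_t\dot H^{-1+\de}$. The critical regularity for conservation of $H$ is
\[
\beta_*=(1+\de)/3 .
\]

Isett and Ma \cite{IM24} proved that $H$ is conserved when $\theta\in L^3_t\dot H^{-1+\de}$ and either $\de<1/2$ and $\La^{-1+\de}\theta\in L^3_t\dot B^{\beta_*}_{3,c(\mathbb N)}$, or $\de=1/2$ and $\theta\in L^3_{t,x}$. Their result builds on \cite{CET,CCFS,IV}. Our first theorem contains it.

\begin{thm}[Conservation]\label{thm:rigid}
Let $0\le\de<1$, and let $\theta$ be a weak solution on $\T^2$ or $\R^2$ with $\La^{-1+\de}\theta\in L^3_t\dot B^{\beta_*}_{3,c_0}$. Then $H$ is almost everywhere constant.
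\end{thm}

This is the easy half of the paper. Our main theorem is the converse. Put $\eta_\de=1/100$ if $\de\le1/2$, and $\eta_\de=(2\de-1)/100$ if $\de>1/2$.

\begin{thm}[Flexibility]\label{thm:flex}
Let $0\le\de<1$, $0<\eta\le\eta_\de$, $2\le p\le\infty$, and
\[
\beta<\beta_*+\eta\Big(\frac3p-1\Big).
\]
Let $T>0$, and let $\theta^0,\theta^1\in C^\infty(\T^2)$ have mean zero. Then there is a weak solution $\theta\in C([0,T];\dot H^{-1+\de}(\T^2))$ with $\theta(0)=\theta^0$, $\theta(T)=\theta^1$ and
\[
\La^{-1+\de}\theta\in C_t\dot B^\beta_{p,\infty}.
\]
There is also such a solution with $\La^{-1+\de}\theta\in L^p_t\dot B^\beta_{\infty,\infty}$.
\end{thm}

For $p<3$ we may take $\beta>\beta_*$. For $p=\infty$ we reach every $\beta<\beta_*$ by taking $\eta$ small. Choosing $\theta^0=0\ne\theta^1$, and using H\"older's inequality in the positive direction, we obtain the following.

\begin{cor}[Sharp thresholds]\label{cor}
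Let $0\le\de<1$ and $1\le r,p\le\infty$. On $[0,T]\times\T^2$:
\begin{enumerate}
\item All weak solutions with $\La^{-1+\de}\theta\in L^r_t\dot B^{\beta_*}_{p,c_0}$ conserve $H$ if and only if $\min(r,p)\ge3$.
\item For each $0<\beta<\beta_*$, some weak solution with $\La^{-1+\de}\theta\in C_tC^\beta_x$ fails to conserve $H$.
\item All weak solutions of SQG in $L^r_tL^p_x$ conserve $H$ if and only if $\min(r,p)\ge3$. For each $\si<1/200$, every smooth mean-zero datum has infinitely many SQG solutions in $C_tH^\si$.
\end{enumerate}
\end{cor}

Nonuniqueness for SQG was first proved in \cite{BSV}; see also \cite{IM21}. Part 2 of the corollary is known for $\de=0$ \cite{GR}, for $\de=1/2$ \cite{DGR,IL}, and for $0\le\de\le1/2$ \cite{Zhao}. The range $\de>1/2$ is left open in \cite{Zhao}.

Those constructions leave the integrability exponents undecided. For SQG they give $\theta\in C_tC^{0-}$, which does not place $\theta$ in any Lebesgue space. The best previous result in the Lebesgue scale is that of Bru\`e, Jin and Nguyen \cite{BJN}, who reach $C_tL^p$ with $p=4/3+10^{-5}$ and pose the range $p<3$ as an open problem. Part 3 solves that problem. It also shows that uniqueness fails for the unforced equation in the class $L^\infty_tL^2_x$, in which Resnick \cite{Res} proved existence. With an external force, nonuniqueness in this class follows from \cite{CFMS}.

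For Euler, Cheskidov and Luo \cite{CL} constructed nonconservative velocities in $L^r_tC^{1/3}_x$ for $r<3/2$, and the sharp time exponent is recorded as open in \cite{Huy}. Part 1 shows that it equals $3$ in two dimensions. The spatial half of part 1 is a two-dimensional counterpart of the theorem of Novack and Vicol \cite{NV}; see also \cite{LZ} for a stochastic scheme in two dimensions.

We do not settle the endpoint $L^3_t\dot B^{\beta_*}_{3,\infty}$. Our solutions are periodic and obey no admissibility condition, so they do not bear on uniqueness among conservative solutions such as those of \cite{DLP}.

\paragraph{The method}
We use convex integration \cite{DLS}, with errors in double divergence form as in \cite{IM21,IM24}. A stress is cancelled by a wave of higher frequency. We solve the equations for the phase of the wave and for the mean flow to very high order. The only significant error that remains is the force needed to create the wave, hold its profile in place and remove it. We let this force accumulate and then release it during short time intervals. Releasing it on the whole torus gives intermittency in time. Releasing it on one thin strip after another gives intermittency in space.

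For $\de\ge1/2$, the self-interaction of a sinusoidal wave is too large for this plan. At $\de=1/2$ we remove it by using a nonlinear profile that is steady to leading order for every nearby wavenumber. We then control the stress through the phase of the wave, and we treat $\de<1/2$ in the same way. For $\de>1/2$ we remove the self-interaction with a second harmonic, which exists because the preceding wave is almost sinusoidal.

The idea of concentrating errors in time comes from Isett's gluing \cite{Is} and the temporal correctors of \cite{CL}. Using different directions at different times, with an iterated correction of the mean flow, is in the spirit of \cite{GR}. Repeated correction of errors within one stage appears in \cite{BMNV,NV}. Modulated nonlinear wavetrains go back to Whitham \cite{Wh}. Formula \eqref{eq:stress} is a version of the divergence form of \cite{IM24}, and is akin to the stress tensor in \cite{Ser}.

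\subsection{Organization of the paper}

Section~\ref{sec:stress} derives a formula for the nonlinearity and proves Theorem~\ref{thm:rigid}. Section~\ref{sec:iter} reduces Theorem~\ref{thm:flex} to an inductive proposition. Sections~\ref{sec:tools} and~\ref{sec:waves} develop the estimates and the waves, and Section~\ref{sec:proof} proves the proposition.

\subsection{Definitions of basic function spaces}

The multiplier $P_{\le\la}$ has a smooth real radial symbol, equal to $1$ for $|\xi|\le\la/2$ and supported in $|\xi|\le\la$. We put $P_j=P_{\le2^{j+1}}-P_{\le2^j}$ and $\|f\|_{\dot B^\beta_{p,\infty}}=\sup_j2^{j\beta}\|P_jf\|_{L^p}$. The subspace $\dot B^\beta_{p,c_0}$ is defined by $2^{j\beta}\|P_jf\|_{L^p}\to0$ as $j\to+\infty$. It contains the space $\dot B^\beta_{p,c(\mathbb N)}$ of \cite{IM24}, and $L^3\subset\dot B^0_{3,c_0}$. On the torus, negative powers of $\La$ annihilate constants.

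We write $\nb^\perp=(-\pr_2,\pr_1)$, $\{f,g\}=\nb^\perp f\cdot\nb g$ and $a\odot b=\frac12(a\otimes b+b\otimes a)$. All tensors called stresses are symmetric, and $R^\circ$ is the trace-free part of $R$. The operator $\cd R=\nb^\perp\cdot\operatorname{div}R$ satisfies $\cd R=\cd R^\circ$. If $\mathcal Sf=2\nb\odot\nb^\perp f$, then $\cd\mathcal Sf=\Delta^2f$. Hence $\mathcal R=\mathcal S\Delta^{-2}$ inverts $\cd$ on periodic functions of mean zero.

\section{The bilinear form and conservation of the Hamiltonian}\label{sec:stress}

Put $s=2-2\de\in(0,2]$, $\psi=\La^{-s}\theta$ and $Q(\theta)=\{\psi,\theta\}$. Let $d\nu=c_sm^{1-s}dm$ on $(0,\infty)$ if $s<2$, and let $\nu$ be the unit mass at $0$ if $s=2$. The constant is chosen so that, for $z>0$,
\begin{equation}\label{eq:nu}
\int\frac{d\nu(m)}{m^2+z}=z^{-s/2},\qquad\text{and hence}\qquad\int\frac{z\,d\nu(m)}{(m^2+z)^2}=\frac s2z^{-s/2}.
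\end{equation}
With $h_m[\theta]=(m^2-\Delta)^{-1}\theta$ we have $\psi=\int h_m\,d\nu$. The identity
\begin{equation}\label{eq:alg}
\{h,(m^2-\Delta)h\}=\cd(\nb h\otimes\nb h)
\end{equation}
therefore gives
\begin{equation}\label{eq:stress}
Q(\theta)=\cd\Sigma(\theta,\theta),\qquad\Sigma(\theta,\theta')=\int\nb h_m[\theta]\odot\nb h_m[\theta']\,d\nu(m).
\end{equation}
By \eqref{eq:nu}, $\Sigma$ is bounded from $\dot H^{-s/2}\times\dot H^{-s/2}$ to $L^1$. So \eqref{eq:stress} is the continuous extension of $Q$.

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $v=\La^{-s/2}\theta$, let $d_i(t)=2^{i\beta_*}\|P_iv\|_{L^3}$, and let $P=P_{\le2^j}$ have kernel $K_j$. Since $\cd P$ maps $L^1$ to $\dot H^{-s/2}$, the function $P\theta$ is absolutely continuous in time with values in $\dot H^{-s/2}$. Also $\langle P\psi,Q(P\theta)\rangle=0$ by density. Thus
\[
\Big|\frac d{dt}\|Pv\|_{L^2}^2\Big|\le C\|\nb^2P\psi\|_{L^3}\,\|P\Sigma(\theta,\theta)-\Sigma(P\theta,P\theta)\|_{L^{3/2}}.
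\]
We apply the commutator identity of \cite{CET} to each $\nb h_m$. It bounds the last factor by $C\int|K_j(y)|\,I(y)^2dy$, where $I(y)$ is the $L^2(d\nu)$ norm of
\[
\|\nb h_m(\cdot-y)-\nb h_m\|_{L^3}\le C\sum_i\min(1,2^i|y|)\frac{2^{i(1+s/2)}}{m^2+4^i}\|P_iv\|_{L^3}.
\]
By Minkowski's inequality and \eqref{eq:nu}, $I(y)\le C|y|^{\beta_*}\sup_id_i$. Since $2-s/2=3\beta_*$, we also have $\|\nb^2P\psi\|_{L^3}\le C\sum_{i\le j}2^{2i\beta_*}d_i$. Therefore
\[
\Big|\frac d{dt}\|Pv\|_{L^2}^2\Big|\le C\,(\sup_id_i)^2\sum_{i\le j}2^{2(i-j)\beta_*}d_i .
\]
The right side tends to $0$ in $L^1_t$ as $j\to\infty$, by dominated convergence. Since $\|Pv\|_{L^2}^2\to H$ in $L^1_t$, the theorem follows.
\end{proof}

\section{The iteration}\label{sec:iter}

Fix $\de$ and $\eta$ as in Theorem~\ref{thm:flex}. We choose $\ep>0$ small, and then $\la_0$ large. Set
\[
\beta_0=\beta_*-\eta,\qquad\gamma=\de-\beta_0=\tfrac{2\de-1}3+\eta,\qquad D=3\eta-10\ep,\qquad\mu\in\{0,D\}.
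\]
Then $1+\gamma=2\beta_0+3\eta$, $-1/3<\gamma<0.35$ and $0.32<\beta_0<2/3$. The choice $\mu=D$ gives intermittency in space, and $\mu=0$ gives intermittency in time. Define
\begin{gather*}
\la_q=\la_0^{(1+\ep)^q},\qquad\om_q=\la_q^{\ep^2},\qquad V_q=\la_q^{\ep\gamma}\om_q^{-1},\qquad T_q\sim\la_q^{-1-\gamma}\om_q^{-2},\\
r_q=\la_{q+1}^{-2\beta_0}\om_q^{-3},\qquad e_q=\la_q^{-2\beta_0-1/4},\qquad n_q=\la_q^{1+\gamma-D+\mu}.
\end{gather*}
Here $T_q$ is a power of $2$, and $\sim$ means equality up to a bounded factor. Choose an integer $J\ge2$ with $(1+\ep)^J=1+\varkappa$ and $0.07\le\varkappa\le0.08$. Then
\begin{equation}\label{eq:kappa}
\varkappa(1+\gamma+2\beta_0)<0.22,\qquad\varkappa(1+\gamma)>(1+\varkappa)D+0.01 .
\end{equation}

A \emph{$q$-cell} is a dyadic subinterval of $[0,1]$ of length $T_q$. A \emph{$q$-strip} is a set $\{x\in\T^2:\operatorname{dist}(x_1,z)\le10\la_q^{-\mu}\}$; it is the whole torus when $\mu=0$. A \emph{$q$-box} is the product of a $q$-cell and a $q$-strip.

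\begin{defn}
A \emph{stress of level $q$} is a tensor field $R$, measurable in time, with spatial Fourier support in $|\xi|\le4\la_q$ and with $|R|\le r_q1_\Gamma+e_q$. Here $\Gamma$ is a union of at most $n_q$ $q$-boxes, no two of which lie over the same cell.
\end{defn}

The \emph{$q$-rescaled variables} are obtained by multiplying $x$ by $\la_q$, $t$ by $\la_q^{1+\gamma}$, and $\theta$ by $\la_q^{1-s-\gamma}$. This preserves the equation. It multiplies $\La^{-s/2}\theta$ by $\la_q^{\beta_0}$ and stresses by $\la_q^{2\beta_0}$.

\begin{defn}
A \emph{flow of level $q$} is a mean-zero function $\theta$ on $[0,1]\times\T^2$, Lipschitz in time and with Fourier support in $|\xi|\le\la_q$, such that:
\begin{enumerate}
\item $\sup_t\|\La^{-s/2}\theta\|_{\dot B^{\beta_0}_{\infty,\infty}}\le1-2^{-q-1}$.
\item $\pr_t\theta+Q(\theta)=\cd(R+R_1+\dots+R_{J-1})$, where $R$ is a sum of two stresses of level $q$, and $R_j$ is a stress of level $q+j$.
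\item If $s<1$, the following holds in $q$-rescaled variables, with $F=(\nb u,\nb^2\theta)$. There is a field $M$, with Fourier support in $|\xi|\le1$, such that
\begin{equation}\label{eq:H}
|M|\le1,\qquad|\nb M|+|\nb F-M\otimes\nb\theta|+|\{\nb\theta,\theta\}|\le V_q^{-1}.
\end{equation}
\end{enumerate}
\end{defn}

Condition \eqref{eq:H} expresses that $\theta$ is locally close to a sinusoidal plane wave.

\begin{prop}\label{prop:main}
Let $\ep$ be small and $\la_0$ large. Let $\theta$ be a flow of level $q\ge0$. Let $d$ have mean zero and Fourier support in $|\xi|\le\la_{q+1}$, with $\sup_t(\|d\|_{C^4}+\|\pr_td\|_{C^4})\le\la_q^{-20}$. Then there is a $w$, vanishing at $t=0,1$, such that $\theta+w+d$ is a flow of level $q+1$ and, for $2\le p\le\infty$,
\begin{equation}\label{eq:incr}
\|\La^{-s/2}w\|_{L^\infty_tL^p_x}\le\la_{q+1}^{-\beta_0}\la_q^{-\mu/p},\qquad
\|\La^{-s/2}w\|_{L^p_tL^\infty_x}\le\la_{q+1}^{-\beta_0}\la_q^{-(D-\mu)/p}.
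\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
We may assume $\beta>0$. Since $\beta<\beta_0+3\eta/p$, we can take $\ep$ so small that $(1+\ep)(\beta-\beta_0)<D/p$. Put
\[
\vartheta_0=(1-t)\theta^0+t\theta^1,\qquad\theta_0=cP_{\le\la_0}\vartheta_0,\qquad d_q=c(P_{\le\la_{q+1}}-P_{\le\la_q})\vartheta_0 .
\]
If $\la_0$ is large, every $d_q$ satisfies the hypothesis of the proposition, for all $0<c\le1$. If $c$ is then small enough, $\theta_0$ is a flow of level $0$, with $R=\mathcal R(\pr_t\theta_0+Q(\theta_0))$, $R_j=0$ and $M=0$.

Define $\theta_{q+1}=\theta_q+w_q+d_q$ by the proposition. By \eqref{eq:incr} with $p=\infty$, the sequence converges in $C_t\dot H^{-s/2}$. The stresses tend to zero uniformly. So the limit is a weak solution from $c\theta^0$ to $c\theta^1$.

Since $\|f\|_{\dot B^\beta_{p,\infty}}\le C\la_{q+1}^\beta\|f\|_{L^p}$ for $f$ of frequency at most $\la_{q+1}$, the series $\sum\La^{-s/2}w_q$ converges in $C_t\dot B^\beta_{p,\infty}$ when $\mu=D$. It converges in $L^p_t\dot B^\beta_{\infty,\infty}$ when $\mu=0$.

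Finally, $c^{-1}\theta(t/c)$ joins $\theta^0$ to $\theta^1$ in time $c$, which can be arbitrarily small. To reach the prescribed time $T$, join $\theta^0$ to $0$, wait, and join $0$ to $\theta^1$.
\end{proof}

\section{Estimates in the rescaled variables}\label{sec:tools}

From now on $q$ is fixed, and we write $\la=\la_q$, $\om=\om_q$, $V=V_q$. Unless stated otherwise we work in $q$-rescaled variables on one $q$-cell. The torus has side $2\pi\la$, and the cell is $[0,\tau]$ with $\tau\sim\om^{-2}$. Put $L=\la_{q+1}/\la_q=\la^\ep$, so that $\om=L^\ep$ and $V=L^\gamma/\om$. Define
\[
N\sim L/\om,\quad\alpha=VN^{s-1},\quad a^2=\alpha^2N^{-s}\sim L^{-2\beta_0}\om^{-s},\quad\ell\sim L^{2\beta_0}\om^9,\quad\vartheta=\la^{D-1}.
\]
The number $\ell$ is a power of $2$. We choose $N$ so that $N\la k_i\in\Z^2$ for the rational vectors $k_i$ of Lemma~\ref{lem:control}. The new wave will have frequency $N$, amplitude $\alpha$, velocity $V$ and stress $a^2$. For small $\ep$,
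\begin{equation}\label{eq:ineq}
a\le1,\quad\om^2\le\min(N,\ell),\quad V\le\min(N,\ell,a^{-2});\qquad\om^4\le V^2\le N^{1-s}\le\ell\ \text{ if }s<1 .
\end{equation}
The inequality $V^2\le N^{1-s}$ holds because $1-s-2\gamma=\frac{2\de-1}3-2\eta>0$.

\subsection{Tame maps}

We write $f=O(c)$ if, for every $k$,
\[
\sup_t\|f\|_{C^k}\le C_k(\log\la)^{C_k}c .
\]
The derivatives are taken in $x$, and in an angle $\si\in\T$ when $f$ depends on one. The symbol $\lesssim$ also allows powers of $\log\la$. Constants depend on $\de,\eta,\ep$, but not on $q$, $\la_0$ or the cell. Any positive power of $\om$ absorbs such factors when $\la_0$ is large.

Homogeneous multipliers of nonnegative order preserve the class $O(c)$, since at most $C\log\la$ dyadic frequencies lie below $1$. By Bernstein's inequality, a flow of level $q$ satisfies
\begin{equation}\label{eq:back}
\nb u=O(1),\qquad\nb\theta=O(1),\qquad u=O(\la^{1/3});\qquad u=O(1)\ \text{ if }s<1 .
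\end{equation}

A map $\mathcal G$ is \emph{tame} if $X,X'=O(1)$ and $X-X'=O(c)$ imply $\mathcal G(X)=O(1)$ and $\mathcal G(X)-\mathcal G(X')=O(c)$. Sums, products, derivatives and compositions with fixed smooth functions preserve tameness. We write $\cO(c)$ for $c$ times a tame map of the unknown. We will use the following immediate consequence:
\begin{equation}\label{eq:picard}
\begin{gathered}
\text{if $\mathcal G(X)=X_0+\cO(\om^{-1})$ with $X_0=O(1)$ fixed, then}\\
\text{$X=\mathcal G^K(X_0)$ satisfies $X=O(1)$ and $X-\mathcal G(X)=O(\om^{-K})$.}
\end{gathered}
\end{equation}
Loss of derivatives is harmless, because we iterate only $K$ times.

We call an error \emph{negligible} if its $C^4$ norm is at most $\la^{-20}$, and write $\simeq$ for equality up to such errors. Every error so described below is $\lesssim\la^C\om^{-K}$, with $C$ independent of $K$. We fix $K=K(\ep)$ large enough for all of them.

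\subsection{Accumulating and releasing an error}

Let $x=\Phi_t(y)$ be the flow of $u$ starting at $t=0$, and let $D_t=\pr_t+u\cdot\nb$. By \eqref{eq:back}, $\nb\Phi_t=\mathrm{Id}+O(\tau)$, so passing between $x$ and $y$ preserves the class $O(c)$. We regard functions of $y$ as functions of $(t,x)$. \emph{All time integrals below are taken at fixed $y$.}

Let $j\in\{q+1,q+J\}$. In the original variables, take a smooth partition of unity $\zeta_n(y_1)$ consisting of about $\la_j^\mu$ standard bumps, supported in intervals of length $8\la_j^{-\mu}$. If $\mu=0$, take the single function $1$. In these variables, trajectories move a distance $\lesssim\la^{-2/3}$ during the cell. So each $\zeta_n$ stays supported in one $j$-strip. After rescaling, $\zeta_n=O(1)$.

Given a dyadic interval $I\subset[0,\tau]$ and $j$-cells $I_n\subset I$, define for $t\in I$
\[
\cB G=\sum_n\zeta_n\frac{1_{I_n}(t)}{|I_n|}\int_IG\,dt',\qquad\cA G=\int_{\inf I}^t(G-\cB G)\,dt' .
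\]
Then $\cA G$ vanishes at both ends of $I$. For $G=O(1)$,
\begin{equation}\label{eq:AB}
D_t\cA G=G-\cB G,\qquad\cA G=O(|I|),\qquad\cB G=O(|I|/|I_n|).
\end{equation}

\subsection{The linearized nonlinearity}

\begin{lem}\label{lem:lin}
Let $\rho=O(1)$ be a symmetric tensor field, and let $\chi=O(1)$ with $\nb\chi=O(\vartheta)$.
\begin{enumerate}
\item[(a)] If $u[\theta']=O(1)$, then $\Sigma(\theta',\cd\rho)=O(1)$ and
\[
|\Sigma(\theta',\cd(\chi^2\rho))-\chi^2\Sigma(\theta',\cd\rho)|\lesssim\vartheta.
\]
\item[(b)] If $\theta$ satisfies \eqref{eq:back}, there is a tame linear operator $\cT$, depending only on $\theta$, such that
\[
2\cd\Sigma(\theta,\cd(\chi^2\rho))=\cd\big(\chi^2(u\cdot\nb\rho+\cT\rho)+E\big),\qquad|E|\lesssim\la^{2/3}\vartheta .
\]
If $\chi=1$, then $E=0$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\|\nb h_m[P_i\theta']\|_\infty\le C2^{is}(m^2+4^i)^{-1}\|P_iu[\theta']\|_\infty$. By \eqref{eq:nu}, the $\nu$-integral of this bound is $C\|P_iu[\theta']\|_\infty$. Uniformly in $m$, the kernel of $\nb(m^2-\Delta)^{-1}\cd P_j$ has $L^1$ norm at most $C2^j$ and first absolute moment at most $C$. Hence
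\begin{equation}\label{eq:dyad}
\|\Sigma(P_i\theta',\cd P_j\rho)\|_\infty\le C2^j\|P_iu[\theta']\|_\infty\|P_j\rho\|_\infty .
\end{equation}
This term has frequency at most $C2^{\max(i,j)}$, so summing gives the first claim of (a). The moment bound shows that the commutator of each of these convolutions with $\chi^2$ has norm $\lesssim\vartheta$ on $L^\infty$. Use this for $2^j\le\la$, and the smoothness of $\rho$ and $\chi^2\rho$ for $2^j>\la$. This proves (a).

By (a), the identity in (b) holds with $\cT_0\rho=2\Sigma(\theta,\cd\rho)-u\cdot\nb\rho$ in place of $\cT\rho$, and with $|E|\lesssim\la^{1/3}\vartheta$. If $s<1$, then $\cT_0$ is tame and we are done.

Let $s\ge1$, and let $\cT_{ij}$ be the contribution of $P_i\theta$ and $P_j\rho$ to $\cT_0\rho$. By \eqref{eq:dyad} and \eqref{eq:back}, the terms with $j\le i+5$ or $2^j\le\la^{-1/3}$ sum to $O(1)$. Let $Y=O(\la^{1/3})$ be the sum of the remaining terms. Each of them has frequency comparable to $2^j$, and
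\[
\cd\cT_{ij}=[P_iu\cdot\nb,\cd]P_j\rho+u[\cd P_j\rho]\cdot\nb P_i\theta .
\]
This is bounded by $C(4^j+2^{(3-s)j}2^{(s-1)i})\|\nb P_iu\|_\infty\|P_j\rho\|_\infty$, and $2^{(3-s)j}2^{(s-1)i}\le4^j$. Thus $\mathcal R\cd Y=O(1)$. Put $U=Y-\mathcal R\cd Y$ and $\cT\rho=\cT_0\rho-U$. Then $\cT$ is tame.

It remains to absorb $\chi^2U$ into $E$. We have $U=\Pi U$, where $\Pi=(1-\mathcal R\cd)(1-P_{\le\la^{-1/3}/100})$. Since $\cd\Pi=0$, we get $\cd(\chi^2U)=\cd([\chi^2,\Pi]U)$. The dyadic piece of this commutator at frequency $2^j$ is $\lesssim2^{-j}\vartheta\la^{1/3}$. Summing over $2^j\ge\la^{-1/3}/400$ gives $\la^{2/3}\vartheta$.
\end{proof}

\subsection{Two-scale expansions}

Let $\phi$ be a phase such that $e^{iN\phi}$ is periodic, $\nb\phi=O(1)$, and $g=|\nb\phi|\in[1/2,2]$. For $f(x,\si)$, write $f^\sharp(x)=f(x,N\phi(x))$, and let $\langle f\rangle$ be the mean in $\si$. Then $\nb f^\sharp=(\tnb f)^\sharp$, where $\tnb=\nb+N\nb\phi\,\pr_\si$. The two components of $\tnb$ commute. The associated bracket is
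\begin{equation}\label{eq:bracket}
\{f,h\}_\sim=\tnb^\perp f\cdot\tnb h=N\big(\pr_\si f\,\{\phi,h\}-\pr_\si h\,\{\phi,f\}\big)+\{f,h\}.
\end{equation}
Put $\mathcal L_m=m^2-g^2\pr_\si^2$, acting on functions with mean zero in $\si$.

\begin{lem}\label{lem:wkb}
Let $\Theta(x,\si)=O(1)$ with $\langle\Theta\rangle=0$. There are $\Psi$, $W$ and $\bar\Sigma$, tame in $(\nb\phi,\Theta)$, such that $\langle\Psi\rangle=0$ and
\begin{align}
\nb\La^{-s}\Theta^\sharp&\simeq N^{-s}\nb\Psi^\sharp,&\Psi&=g^{-s}|\pr_\si|^{-s}\Theta+\cO(N^{-1}),\label{eq:psi}\\
\langle\{\Psi,\Theta\}_\sim\rangle&\simeq\cd\bar\Sigma,&\bar\Sigma&=\nb\phi\otimes\nb\phi\int\langle(\pr_\si\mathcal L_m^{-1}\Theta)^2\rangle\,d\nu+\cO(N^{-1}),\label{eq:sig}\\
\Theta^\sharp&\simeq N^{-2}\cd W^\sharp.\label{eq:W}
\end{align}
Here $\Psi$ and $W$ are linear in $\Theta$, and $\bar\Sigma$ is quadratic. Their values at $x$ depend only on finitely many $x$-derivatives of $\Theta$ at $x$.
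\end{lem}

\begin{proof}
We have $N^2m^2-\tnb\cdot\tnb=N^2(\mathcal L_m-N^{-1}\mathcal N)$, where $\mathcal N=(2\nb\phi\cdot\nb+\Delta\phi)\pr_\si+N^{-1}\Delta$. Expanding in a Fourier series in $\si$ shows that $(1+m^2)\mathcal L_m^{-1}$ is tame, uniformly in $m\ge0$. Set
\[
H_m=\sum_{j<K}N^{-j}\mathcal L_m^{-1}(\mathcal N\mathcal L_m^{-1})^j\Theta=\cO\big((1+m^2)^{-1}\big).
\]
The sum telescopes, giving
\begin{equation}\label{eq:param}
N^{-2}(N^2m^2-\tnb\cdot\tnb)H_m=\Theta+O(N^{-K}).
\end{equation}
Define
\[
\Psi=\int H_m\,d\nu,\qquad\bar\Sigma=N^{-2}\int\langle\tnb H_m\otimes\tnb H_m\rangle\,d\nu .
\]
Their leading terms are as stated, by \eqref{eq:nu}.

Evaluate \eqref{eq:param} at $\si=N\phi$ and apply $\nb(N^2m^2-\Delta)^{-1}$. This shows that $\nb h_{Nm}[\Theta^\sharp]=N^{-2}\nb H_m^\sharp$, up to an error $\lesssim\la^CN^{-K}(1+m^2)^{-1}$ in $C^4$. Integrating, with $d\nu(Nm)=N^{2-s}d\nu(m)$, gives \eqref{eq:psi}.

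Identity \eqref{eq:alg} holds with $\tnb$ in place of $\nb$, and $\langle\tnb f\rangle=\nb\langle f\rangle$. Together with \eqref{eq:param}, this gives \eqref{eq:sig}.

Finally, two applications of \eqref{eq:param} with $m=0$ give $\Theta^\sharp\simeq N^{-4}\Delta^2f^\sharp$ with $f$ tame. Take $W=2N^{-2}\tnb\odot\tnb^\perp f$.
\end{proof}

\section{The reference waves}\label{sec:waves}

\subsection{The profile}

If $s<1$, let $Z(g,\si)=\cos\si$. If $s\ge1$, let $Z$ be the profile in the next lemma, which is a standard bifurcation argument \cite{CR}.

\begin{lem}\label{lem:profile}
There are a constant $c_0$ and a smooth function $Z(g,\si)$, defined for $g$ near $1$ and odd in $\si$, such that $Z(g,\cdot)\ne0$ and
\[
Z=c_0(\Psi_*+\Psi_*^3),\qquad\text{where }\Psi_*=g^{-s}|\pr_\si|^{-s}Z .
\]
\end{lem}

\begin{proof}
Consider the equation $Y=c\,|\pr_\si|^{-s}(Y+zY^3)$ for odd $Y\in H^1(\T)$, with $Y-\sin\si$ orthogonal to $\sin\si$. At $z=0$ it has the solution $(c,Y)=(1,\sin\si)$. The linearization $(\dot c,\dot Y)\mapsto(1-|\pr_\si|^{-s})\dot Y-\dot c\sin\si$ is an isomorphism onto the odd functions in $H^1$. So there is a smooth curve of solutions $(c(z),Y(z))$. The equation shows that this curve is smooth in every $H^k$.

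Pairing the equation with $\sin\si$ gives $c'(0)=-3/4$. Fix a small $z_0>0$ with $c'(z_0)\ne0$, and put $c_0=c(z_0)$. For $g$ near $1$, define $z(g)$ by $c(z)=c_0g^{-s}$. Take $\Psi_*=\sqrt z\,Y(z)$ and $Z=g^s|\pr_\si|^s\Psi_*$.
\end{proof}

In both cases, $S(g)=\int\langle(\pr_\si\mathcal L_m^{-1}Z)^2\rangle\,d\nu$ is smooth and positive. By \eqref{eq:sig}, the leading stress of the profile $AZ$ is $A^2S(g)\nb\phi\otimes\nb\phi$. Its linearization at $A=1$, $\nb\phi=k$, $|k|=1$, in the direction $(b,\xi)$, is
\[
\mathcal Y_k(b,\xi)=\big(2S(1)b+S'(1)\,k\cdot\xi\big)k\otimes k+2S(1)\,k\odot\xi .
\]

\begin{lem}\label{lem:control}
There are rational unit vectors $k_1,\dots,k_{n_*}$, with $n_*$ a power of $2$ and $\sum(k_i\otimes k_i)^\circ=0$, for which the following holds. Every trace-free symmetric field $Y(y)$ can be written as
\[
Y=\sum_iY_i,\qquad Y_i=\mathcal Y_{k_i}(b_i,\nb_y\varphi_i)^\circ,
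\]
where $\varphi_i$ is periodic and $(b_i,\nb_y\varphi_i)$ is a tame linear function of $Y$. If $s\ge1$, the $b_i$ are constants. If $s<1$, then $\varphi_i=0$.
\end{lem}

\begin{proof}
The vectors will come in pairs $k,k^\perp$, which gives $\sum(k_i\otimes k_i)^\circ=0$. Include $(1,0)$ and $(3/5,4/5)$. Then the matrices $(k_i\otimes k_i)^\circ$ span the trace-free symmetric matrices. This settles the case $s<1$. When $s\ge1$, it takes care of the mean of $Y$.

For $\xi=(1,0)$, consider $\mathcal Y_k(0,\xi)^\circ$. It is nonzero and off-diagonal when $k=(0,1)$. Its diagonal entries differ by $\sqrt2S(1)$ when $k=(1,1)/\sqrt2$. So these two matrices are independent. By rotation, density of the rational unit vectors and compactness, we can choose the $k_i$ so that
\[
\mathsf M(\xi):(z_i)\mapsto\sum_iz_i\mathcal Y_{k_i}(0,\xi)^\circ
\]
is onto for every $\xi\ne0$. Add pairs until $n_*$ is a power of $2$. At nonzero frequencies, define $(\hat\varphi_i)=-\sqrt{-1}\,\mathsf M^T(\mathsf M\mathsf M^T)^{-1}\hat Y$. Then $Y\mapsto\nb_y\varphi_i$ is a real multiplier of order zero.
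\end{proof}

\subsection{The phase}

If $s\ge1$, put $\Omega(\phi,\theta)=0$ and $\phi_i=k_i\cdot y$. If $s<1$, the gradient of the background has a large dispersive effect on the wave, and we put
\[
\Omega(\phi,\theta)=N^{-s}|\nb\phi|^{-s}\{\phi,\theta\}.
\]
The next lemma provides the phases in this case. Its last assertion allows us to divide the self-interaction by $\{\phi,\theta\}$, even where that quantity vanishes.

\begin{lem}\label{lem:phase}
Let $s<1$. Assume \eqref{eq:back} and $M=O(1)$. Assume also that $D_t\theta$, $\nb M$, $\nb F-M\otimes\nb\theta$ and $\{\nb\theta,\theta\}$ are $O(V^{-1})$. Then there are phases $\phi_i$, with $\phi_i-k_i\cdot y$ periodic, and functions $c_i=O(1)$ with $D_tc_i=O(1)$, such that
\begin{gather*}
\nb\phi_i=k_i+O(\tau),\qquad D_t\phi_i+\Omega(\phi_i,\theta)=O(\tau^K),\\
\nb|\nb\phi_i|^{-s}=c_i\nb\theta+O(V^{-1}).
\end{gather*}
\end{lem}

\begin{proof}
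We define a class $\mathcal E$ of functions. Its generators are the bounded constants, the functions of size $O(V^{-1})$, and the entries of $M$, $F$ and $\nb\theta\otimes\nb\theta$. We close it under a bounded number of the following operations: composing with a fixed smooth function of several variables, and $f\mapsto\int_0^tf\,dt'$. We claim that
\begin{equation}\label{eq:even}
f\in\mathcal E\quad\Longrightarrow\quad\nb f=c\,\nb\theta+O(V^{-1})\ \text{ for some }c\in\mathcal E .
\end{equation}
For $M$ and $F$ this is assumed. The bound on $\{\nb\theta,\theta\}$ gives $\nb(\pr_j\theta\,\pr_l\theta)=2\pr_j\pr_l\theta\,\nb\theta+O(V^{-1})$. The chain rule handles compositions. Finally, $\nb_y\theta$ is independent of time up to $O(V^{-1})$. So if $f$ has coefficient $c$, then $\int_0^tf$ has coefficient $\int_0^tc$. This proves \eqref{eq:even}.

Put $\phi^0=k_i\cdot y$ and $\phi^{n+1}=k_i\cdot y-\int_0^t\Omega(\phi^n,\theta)\,dt'$, and let $\phi_i=\phi^{K+1}$. Each step gains a factor $\tau$, which gives the first two assertions. The gradient $\xi=\nb\phi^{n+1}$ satisfies
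\[
\xi_l=(k_i)_l-\int_0^t\big(\pr_lu\cdot\xi+\pr_l\Omega(\phi^n,\theta)\big)\,dt',
\]
and $\nb\phi^0$ satisfies the same equation without $\Omega$.

Suppose that $\nb\phi^n\in\mathcal E$. Then $\Omega(\phi^n,\theta)=f\cdot\nb\theta$ with $f\in\mathcal E$, so $\nb\Omega(\phi^n,\theta)\in\mathcal E$ by \eqref{eq:even}. Iterating the linear integral equation $K$ times leaves a remainder $O(\tau^K)$, which is $O(V^{-1})$. Hence $\xi\in\mathcal E$. The same argument starts the induction.

It follows that $|\nb\phi_i|^{-s}=1+\int_0^tf\,dt'$ for some $f\in\mathcal E$. Take for $c_i$ the time integral of the coefficient of $f$ in \eqref{eq:even}.
\end{proof}

\section{Proof of the inductive proposition}\label{sec:proof}

The stresses $R_1,\dots,R_{J-1}$ are left unchanged. We replace $R$ by a stress of level $q+1$ and a stress of level $q+J$.

Call a $q$-cell \emph{active} if it carries a box of either of the two stresses that make up $R$. There are at most $2n_q$ active cells. On each of them, choose a time-independent cutoff $0\le\chi(x_1)\le1$ with $\nb\chi=O(\vartheta)$. In the original variables, we require that $\chi=1$ within distance $\la^{-\mu}$ of the strips over that cell, and that $\chi=0$ beyond distance $2\la^{-\mu}$. On the other cells, put $\chi=0$.

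In rescaled variables, $R$ equals its convolution with a fixed Schwartz function. Hence
\[
R=O(a^2/\om),\qquad E_0:=(1-\chi^2)R=O(\la^{-1/4}).
\]

\subsection{Postponing the small, diffuse part of the stress}

On each cell, form $\cA$ and $\cB$ with $I=[0,\tau]$ and $j=q+J$. There are at most $C\la^{(1+\varkappa)\mu}$ bumps, and at least $C^{-1}\la^{\varkappa(1+\gamma)}$ available $j$-cells. By \eqref{eq:kappa}, we can choose the $I_n$ distinct. By \eqref{eq:kappa} again, the total number of boxes used on $[0,1]$ is at most $CT_q^{-1}\la^{(1+\varkappa)\mu}\le n_{q+J}$.

Use \eqref{eq:picard} to solve, up to $O(\om^{-K})$, the equation
\[
G=-\la^{1/4}E_0-\cT\cA G-\la^{-1/4}\Sigma(\cd\cA G,\cd\cA G).
\]
Its right side is $-\la^{1/4}E_0+\cO(\tau)$. Put $w_1=\la^{-1/4}\cd\cA G$ and $R''=-\la^{-1/4}\cB G$. By Lemma~\ref{lem:lin}(b) with $\chi=1$,
\begin{equation}\label{eq:w1}
\pr_tw_1+Q(\theta+w_1)-Q(\theta)\simeq\cd(R''-E_0).
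\end{equation}
The stress $R''$ is supported in the chosen boxes. By \eqref{eq:AB} and \eqref{eq:kappa},
\begin{equation}\label{eq:R2}
R''=O(\la^{-1/4}T_q/T_{q+J})=O(\la^{-0.02}\,\la^{2\beta_0}r_{q+J}).
\end{equation}

The function $\theta+w_1$ still satisfies \eqref{eq:back}. If $s<1$, it also satisfies the hypotheses of Lemma~\ref{lem:phase}. Indeed, the bounds involving $M$ and the bracket follow from \eqref{eq:H}, Bernstein's inequality and $\la^{-1/4}\le V^{-1}$. The quantity $\pr_t\theta+Q(\theta)$ has frequency at most $2$, and is $\cd$ of a stress bounded by $Ca^2$. So it is $O(a^2)$. By \eqref{eq:w1} and \eqref{eq:R2}, the same is true for $\theta+w_1$, and $a^2\le V^{-1}$.

\subsection{The equations for the wave}

In this subsection and the next, $\theta$ stands for $\theta+w_1$, and $u,D_t,y,\cT$ refer to this new background. On an active cell we seek a perturbation
\[
w_2=\cd(\chi^2\rho)+\alpha(\chi\Theta)^\sharp,\qquad\rho,\Theta=O(1),\qquad\langle\Theta\rangle=0 .
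\]
On the other cells, $w_2=0$. Put $\bar\theta=\theta+\cd(\chi^2\rho)$, $u'=u[\bar\theta-\theta]$ and $\Omega=\Omega(\phi,\bar\theta)$.

Apply Lemma~\ref{lem:wkb} to $\chi\Theta$, and separate the $\si$-mean of the self-interaction from the rest. Then use Lemma~\ref{lem:lin}, and move $\chi$ past all derivatives. Since $\alpha N^{-s}=V/N$, the result is
\begin{equation}\label{eq:expand}
\begin{split}
\pr_tw_2+Q(\theta+w_2)&-Q(\theta)+\cd(\chi^2R)\\
&\simeq\cd(\chi^2\mathcal M^\circ+E_1)+\alpha\big(\chi\mathcal P+N\chi\mathcal F\,\pr_\si\Theta+E_2\big)^\sharp .
\end{split}
\end{equation}
Here, with $\Psi$ and $\bar\Sigma$ formed from $\Theta$,
\begin{align*}
\mathcal M&=D_t\rho+R+\cT\rho+\Sigma(\bar\theta-\theta,\cd\rho)+a^2\bar\Sigma,\\
\mathcal F&=D_t\phi+u'\cdot\nb\phi+\Omega,\\
\mathcal P&=D_t\Theta+u'\cdot\nb\Theta-N\Omega\,\pr_\si\Theta+N^{-s}\{\Psi,\bar\theta\}_\sim+\chi\frac VN\big(\{\Psi,\Theta\}_\sim-\langle\{\Psi,\Theta\}_\sim\rangle\big).
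\end{align*}
The terms $E_1$ and $E_2$ collect the commutators with $\chi$. They satisfy
\begin{equation}\label{eq:E12}
|E_1|\lesssim\la^{2/3}\vartheta,\qquad E_2=O(\la^{1/3}\vartheta),\qquad\langle E_2\rangle=0 .
\end{equation}
For $E_2$, note that each term contains a derivative of $\chi$, multiplied by a factor of size $O(N+\la^{1/3})$. Also $\langle\mathcal P\rangle=0$.

\subsection{Solving the equations}

Divide the cell into $n_*$ equal intervals $I^i$. Choose smooth functions $f_i(t)$ supported in $I^i$, with $|f_i|+\tau|f_i'|\le C$ and $\int f_i^2\,dt=\tau$.

Divide the cell also into $\ell$ equal \emph{blocks}. On each block, form $\cA$ and $\cB$ with $j=q+1$. At most $CL^\mu$ bumps meet the support of $\chi$ during the cell. The number of $(q+1)$-cells in a block is
\[
\frac{T_q}{\ell T_{q+1}}\ge C^{-1}L^{1+\gamma-2\beta_0}\om^{-9}=C^{-1}L^D\om .
\]
So we can give those bumps distinct cells, and we assign the other bumps arbitrarily. On $[0,1]$, the support of $\chi\cB(\cdot)$ is then contained in at most $Cn_q\ell L^\mu$ boxes, no two over the same cell. This number is at most $n_qL^{2\beta_0+\mu}\om^{10}=n_{q+1}$.

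The unknown is $X=(X_1,X_2,X_3)$. Here $X_1(t,x)$ is a trace-free symmetric tensor, $X_2(t,x)$ is a scalar, and $X_3(t,x,\si)$ has mean zero in $\si$. Given $X=O(1)$, apply Lemma~\ref{lem:control} to
\[
Y=-\frac1\tau\int_0^\tau\big(\om a^{-2}R^\circ+X_1\big)\,dt
\]
to obtain $b_i,\varphi_i,Y_i$. Define
\[
\rho=-\int_0^t\Big(R^\circ+a^2\om^{-1}X_1+a^2\sum_if_i^2\big(S(1)(k_i\otimes k_i)^\circ+\om^{-1}Y_i\big)\Big)\,dt'.
\]
For $t\in I^i$, define
\begin{gather*}
\phi=\phi_i+\om^{-1}\varphi_i+a^2\int_0^tX_2\,dt',\qquad A=f_i\,(1+\om^{-1}b_i),\\
\Theta=A\,Z(g,\si)+B\cos2\si+\tau^{-1}\cA X_3,\qquad
B=\begin{cases}0,&s\ge1,\\[2pt]-\dfrac{\chi VA^2c_ig^s}{4(1-2^{-s})N^{1-s}},&s<1.\end{cases}
\end{gather*}
The choice of $Y$ gives $\rho(0)=\rho(\tau)=0$. Also $\Theta$ vanishes at the endpoints of each $I^i$. So $w_2$ is Lipschitz in time and vanishes at the endpoints of the cell. Moreover,
\begin{equation}\label{eq:sizes}
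\begin{gathered}
\rho=\cO(a^2\tau),\qquad\nb\phi=k_i+\om^{-1}\nb_y\varphi_i+\cO(\tau),\qquad D_t\nb\phi=\cO(1),\\
\tau^{-1}\cA X_3=\cO(\ell^{-1}),\qquad B=\cO(VN^{s-1})\ \text{ if }s<1 .
\end{gathered}
\end{equation}
In particular $g=1+\cO(\om^{-1})$ lies in the domain of $Z$.

\paragraph{The mean flow}
By \eqref{eq:ineq} and \eqref{eq:sizes}, $\Theta=AZ+\cO(\om^{-2})$. So \eqref{eq:sig} and Taylor's formula give
\[
\bar\Sigma^\circ=f_i^2\big(S(1)(k_i\otimes k_i)^\circ+\om^{-1}Y_i\big)+\cO(\om^{-2}).
\]
By Lemma~\ref{lem:lin}, $\cT\rho+\Sigma(\bar\theta-\theta,\cd\rho)=\cO(a^2\tau)$. Hence
\begin{equation}\label{eq:M}
\mathcal M^\circ=-a^2\om^{-1}\big(X_1+\cO(\om^{-1})\big).
\end{equation}

\paragraph{The phase}
We have $u'=\cO(a^2\tau)$. Also $\Omega(\phi,\bar\theta)-\Omega(\phi_i,\theta)=\cO(a^2\tau)$, because $\varphi_i=0$ when $s<1$. The equation for $\phi_i$ therefore gives
\begin{equation}\label{eq:F}
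\mathcal F=a^2\big(X_2+\cO(\tau)\big).
\end{equation}

\paragraph{The profile}
We claim that
\begin{equation}\label{eq:key}
\mathcal P-D_t\Theta=\cO(1).
\end{equation}
For a profile $f$, put $f_0=g^{-s}|\pr_\si|^{-s}f$ and $\mathcal H(f)=\pr_\si f_0\{\phi,f\}-\pr_\si f\{\phi,f_0\}$. By \eqref{eq:bracket}, \eqref{eq:psi} and $V\le N$,
\begin{equation}\label{eq:lead}
\mathcal P-D_t\Theta=\chi V\big(\mathcal H(\Theta)-\langle\mathcal H(\Theta)\rangle\big)+N^{1-s}\{\phi,\bar\theta\}\pr_\si\Theta_0-N\Omega\,\pr_\si\Theta+\cO(1).
\end{equation}
Since $V\le\ell$ and $N^{1-s}\le\ell$, the part $\tau^{-1}\cA X_3$ of $\Theta$ contributes only $\cO(1)$ to these terms.

Suppose $s\ge1$. Then $\Omega=0$ and $N^{1-s}\le1$. The amplitude $A$ is constant in space, and $Z$ is a fixed function of $Z_0=\Psi_*$ by Lemma~\ref{lem:profile}. Hence $\mathcal H(AZ)=A^2\mathcal H(Z)=0$, and \eqref{eq:key} follows.

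Suppose $s<1$. The second and third terms of \eqref{eq:lead} add up to
\[
N^{1-s}g^{-s}\{\phi,\bar\theta\}\,\pr_\si(|\pr_\si|^{-s}-1)\Theta .
\]
This operator annihilates $A\cos\si$. It maps $B\cos2\si$ to $-\frac12\chi VA^2c_i\{\phi,\bar\theta\}\sin2\si$. On the other hand, a direct computation gives
\[
\mathcal H(A\cos\si)=\tfrac12A^2\{\phi,g^{-s}\}\sin2\si .
\]
By Lemma~\ref{lem:phase} and $a^2\le V^{-1}$, we have $\{\phi,g^{-s}\}=c_i\{\phi,\bar\theta\}+\cO(V^{-1})$. So these two contributions cancel up to $\cO(1)$. The terms of $V\mathcal H(\Theta)$ involving $B$ are $\cO(V^2N^{s-1})=\cO(1)$. This proves \eqref{eq:key}.

By \eqref{eq:ineq} and \eqref{eq:sizes}, and by $D_tc_i=O(1)$ when $s<1$,
\[
D_t(AZ+B\cos2\si)=f_i'Z(1,\si)+\cO(\tau^{-1}\om^{-1}).
\]
Combining this with \eqref{eq:AB} and \eqref{eq:key}, we obtain
\begin{equation}\label{eq:P}
\tau\mathcal P+\cB X_3=X_3+\tau f_i'Z(1,\si)+\cO(\om^{-1}).
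\end{equation}

By \eqref{eq:M}, \eqref{eq:F} and \eqref{eq:P}, the system $\mathcal M^\circ=0$, $\mathcal F=0$, $\tau\mathcal P=-\cB X_3$ has the form $X=X_0+\cO(\om^{-1})$. We solve it up to $O(\om^{-K})$ by \eqref{eq:picard}. Then \eqref{eq:expand} becomes
\begin{equation}\label{eq:w2}
\pr_tw_2+Q(\theta+w_2)-Q(\theta)+\cd(\chi^2R)\simeq\cd E_1+\alpha E_2^\sharp-\alpha\tau^{-1}(\chi\cB X_3)^\sharp .
\end{equation}

\subsection{The new stresses}

By \eqref{eq:W}, the last term of \eqref{eq:w2} is $\simeq\cd R'$, where $R'$ is supported in the $(q+1)$-boxes chosen above. By \eqref{eq:AB},
\[
|R'|\lesssim\frac{\alpha}{N^2\tau}\cdot\frac{T_q}{\ell T_{q+1}}\sim L^{-4\beta_0}\om^{-5-s+2\ep}.
\]
On the other hand, $\la^{2\beta_0}r_{q+1}=L^{-4\beta_0}\om^{-2\beta_0-3-3\ep}$. Since $2\beta_0<4/3$, we get $|R'|\le\frac12\la^{2\beta_0}r_{q+1}$.

By \eqref{eq:E12}, \eqref{eq:W} and $\alpha N^{-2}\le1$, the other two terms are $\simeq\cd E$, where
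\[
|E|\lesssim\la^{-1/3+D}\le\la^{-0.3}.
\]
This is smaller than $\la^{2\beta_0}e_{q+1}=\la^{-1/4}L^{-2\beta_0-1/4}$ by a power of $\la$.

Now let $\theta$ again denote the given flow. In the original variables, let $w$ be the mean-zero part of $P_{\le\la_{q+1}}(w_1+w_2)$. In rescaled variables, the functions $w_1+w_2$, $\pr_t(w_1+w_2)$, $R'$ and $R''$ have $C^k$ norms $\lesssim\la^CN^k$, with $C$ independent of $k$. Truncating them at a frequency comparable to $L\sim\om N$ therefore changes them negligibly. The means of $w_2$ and $\pr_tw_2$ are negligible by \eqref{eq:W}.

Add \eqref{eq:w1} and \eqref{eq:w2}, and return to the original variables. We obtain
\[
\pr_t(w+d)+Q(\theta+w+d)-Q(\theta)+\cd R=\cd(R'+R''+E+E').
\]
Here $E'$ is $\mathcal R$ applied to the negligible errors and to the terms involving $d$, so $|E'|\le\la^{-10}$.

The left side has frequency at most $2\la_{q+1}$, so we may apply $P_{\le4\la_{q+1}}$ to each stress on the right. This changes $R'$ and $R''$ by at most $\la^{-10}$, which is much less than $e_{q+J}$. It multiplies the bounds on $E$ and $E'$ by a constant. Thus the projection of $R'+E+E'$ is a stress of level $q+1$. By \eqref{eq:R2}, the projection of $R''$ is a stress of level $q+J$. Together with $R_1,\dots,R_{J-1}$, these give condition 2 for a flow of level $q+1$.

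\subsection{The size and shape of the perturbation}

The operator $\La^{-s/2}\cd$ has order $1+\de\in[1,2)$. A dyadic decomposition gives, for every $N'>0$,
\[
\|\La^{-s/2}\cd f\|_{L^p}\le C(N')^{1+\de}\big(\|f\|_{L^p}+(N')^{-3}\|\nb^3f\|_{L^p}\big).
\]
We apply this with $N'=1$ to $\chi^2\rho$. We apply it with $N'=N$ to the tensor $\alpha N^{-2}W^\sharp$ that represents $\alpha(\chi\Theta)^\sharp$ in \eqref{eq:W}. Both tensors are supported in $\operatorname{supp}\chi$, and $\alpha N^{\de-1}=a$.

In the original variables, $\operatorname{supp}\chi$ has measure at most $C\la^{-\mu}$. Also $\la^{-\beta_0}a\sim\la_{q+1}^{-\beta_0}\om^{-s/2}$. Hence
\[
\|\La^{-s/2}w(t)\|_{L^p}\lesssim\la_{q+1}^{-\beta_0}\om^{-s/2}\la^{-\mu/p}\,1_{\rm active}(t)+\la^{-\beta_0-1/4},
\]
where the last term accounts for $w_1$ and the negligible errors. The active cells have total length at most $2n_qT_q\le C\la^{\mu-D}$. This proves \eqref{eq:incr}. It also gives $\|\La^{-s/2}(w+d)\|_{\dot B^{\beta_0}_{\infty,\infty}}\le\om^{-s/4}\le2^{-q-2}$, which is condition 1 at level $q+1$.

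It remains to check \eqref{eq:H} at level $q+1$ when $s<1$. Passing from $q$-rescaled to $(q+1)$-rescaled variables multiplies $\nb$ by $L^{-1}$ and $\theta$ by $L^{1-s-\gamma}$. On an active cell, put
\[
z=L^{1-s-\gamma}\alpha\chi A\cos(N\phi),\qquad\xi=(N/L)\nb\phi,
\]
with $\nb\phi$ computed in the $q$-rescaled variables. Then $|z|\lesssim\om^{-s}$ and $|\xi|\sim\om^{-1}$. In the new variables, the derivatives of $\xi$ and $\chi A$ are $\lesssim L^{-1}$.

By \eqref{eq:psi}, \eqref{eq:sizes} and $\nb\bar\theta,\nb u[\bar\theta]=O(1)$, the new flow $\theta_+=\theta+w+d$ satisfies
\[
\nb\theta_+=\nb z,\qquad\nb^2\theta_+=-z\,\xi\otimes\xi,\qquad\nb u[\theta_+]=-z\,|\xi|^{-s}\xi\otimes\xi^\perp
\]
in the new variables, up to errors whose $C^1$ norms are
\[
\lesssim VN^{s-1}+\ell^{-1}+N^{-1}+L^{-s-\gamma}\le L^{-\gamma-c}.
\]
Here $c>0$ is independent of $\ep$, because $1-s>2\gamma$, $2\beta_0>\gamma$, $\gamma<1$ and $s>0$. Up to an error of the same size, $\nb z$ is parallel to $\xi$.

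Take $M=-(|\xi|^{-s}\xi\otimes\xi^\perp,\ \xi\otimes\xi)$, truncated to frequencies at most $1$. The truncation changes it negligibly, and $|M|\lesssim\om^{s-2}$. On inactive cells, take $z=0$ and $M=0$. All three quantities in \eqref{eq:H} are then $\lesssim L^{-\gamma-c}$. Since $V_{q+1}^{-1}\ge L^{-(1+\ep)\gamma}$, condition 3 holds for small $\ep$. This completes the proof of Proposition~\ref{prop:main}. \qed

\begin{thebibliography}{99}
\bibitem{BJN} E. Bru\`e, R. Jin, Q.-H. Nguyen. Flexibility for the SQG equation with an $L^{4/3+}$ active scalar. arXiv:2608.16641.
\bibitem{BMNV} T. Buckmaster, N. Masmoudi, M. Novack, V. Vicol. \emph{Intermittent convex integration for the 3D Euler equations}. Ann. of Math. Studies 217, 2023.
\bibitem{BSV} T. Buckmaster, S. Shkoller, V. Vicol. Nonuniqueness of weak solutions to the SQG equation. \emph{Comm. Pure Appl. Math.} 72 (2019).
\bibitem{CFMS} \'A. Castro, D. Faraco, F. Mengual, M. Solera. Unstable vortices, sharp non-uniqueness with forcing, and global smooth solutions for the SQG equation. Preprint, 2025.
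\bibitem{CCFS} A. Cheskidov, P. Constantin, S. Friedlander, R. Shvydkoy. Energy conservation and Onsager's conjecture for the Euler equations. \emph{Nonlinearity} 21 (2008).
\bibitem{CL} A. Cheskidov, X. Luo. Sharp nonuniqueness for the Navier--Stokes equations. \emph{Invent. Math.} 229 (2022).
\bibitem{CET} P. Constantin, W. E, E. Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.} 165 (1994).
\bibitem{CR} M. Crandall, P. Rabinowitz. Bifurcation from simple eigenvalues. \emph{J. Funct. Anal.} 8 (1971).
\bibitem{DGR} M. Dai, V. Giri, R.-O. Radu. An Onsager-type theorem for SQG. arXiv:2407.02582.
\bibitem{DLS} C. De Lellis, L. Sz\'ekelyhidi Jr. Dissipative continuous Euler flows. \emph{Invent. Math.} 193 (2013).
\bibitem{DLP} L. De Rosa, M. Latocca, J. Park. Global existence, Hamiltonian conservation and vanishing viscosity for the surface quasi-geostrophic equation. arXiv:2509.01268.
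\bibitem{GR} V. Giri, R.-O. Radu. The Onsager conjecture in 2D: a Newton--Nash iteration. \emph{Invent. Math.} 238 (2024).
\bibitem{Huy} L. Huysmans. The sharp well-posedness threshold for transport and applications to fluid equations. arXiv:2612.05928.
\bibitem{Is} P. Isett. A proof of Onsager's conjecture. \emph{Ann. of Math.} 188 (2018).
\bibitem{IL} P. Isett, S. Looi. A proof of Onsager's conjecture for the SQG equation. arXiv:2407.02578.
\bibitem{IM21} P. Isett, A. Ma. A direct approach to nonuniqueness and failure of compactness for the SQG equation. \emph{Nonlinearity} 34 (2021).
\bibitem{IM24} P. Isett, A. Ma. On the conservation laws and the structure of the nonlinearity for SQG and its generalizations. arXiv:2403.08279.
\bibitem{IV} P. Isett, V. Vicol. H\"older continuous solutions of active scalar equations. \emph{Ann. PDE} 1 (2015).
\bibitem{LZ} Z. Liu, W. Zhong. A stochastic convex integration scheme for the intermittent Onsager theorem in two-dimensional domains. arXiv:2608.30582.
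\bibitem{NV} M. Novack, V. Vicol. An intermittent Onsager theorem. \emph{Invent. Math.} 233 (2023).
\bibitem{Res} S. Resnick. \emph{Dynamical problems in non-linear advective partial differential equations}. Ph.D. thesis, University of Chicago, 1995.
\bibitem{Ser} S. Serfaty. Mean field limit for Coulomb-type flows. \emph{Duke Math. J.} 169 (2020).
\bibitem{Wh} G. B. Whitham. \emph{Linear and nonlinear waves}. Wiley, 1974.
\bibitem{Zhao} X. Zhao. An Onsager-type theorem for general 2D active scalar equations. arXiv:2412.11094.
\end{thebibliography}

\end{document}
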